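# The Dependence of Arbitrarily Coupled Gaussian Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Centered Gaussian processes $X^1,\dots,X^r$, with variances at most one and a common index set, are placed on one probability space by a coupling that need not be jointly Gaussian. We consider the largest achievable average distance $\Delta$ between the law of $(X^1(t),\dots,X^r(t))$ and the product of its marginals. We prove that $\delta/e\le\Delta\le\omega_r(\delta)$, where $\delta$ is the largest average correlation that a jointly Gaussian coupling can create between two of the processes, and $\omega_r(\delta)\to0$ as $\delta\to0$. The function $\omega_r$ depends on neither the dimension nor the covariances. As a consequence, we solve the disjointness problem for Gaussian actions of every locally compact second countable amenable group: two such actions are disjoint if and only if their representations admit no nonzero invariant random intertwiner, and pairwise disjoint Gaussian actions are mutually disjoint. The criterion fails for every countable group that contains a nonabelian free subgroup. We also show that random spherical harmonics are asymptotically independent under all couplings exactly when the gaps between their degrees tend to infinity. The main tools are an information bound that makes any coupling sequential across spectral scales, and an estimate of its nonlinear part on one scale.

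## I. Introduction

A coupling realizes several random processes with prescribed laws on one probability space, and the basic question is how much dependence those laws permit. In Ornstein's theory and in optimal transport with per-letter costs, dependence is measured by choosing an index at random and examining the joint law of the values there. In ergodic theory, the couplings must be invariant under a group and are called joinings. Systems whose only joining is the independent one are *disjoint*, a notion due to Furstenberg [1].

For Gaussian laws and squared error, the answer is classical. Gray, Neuhoff and Shields [2] computed the optimal joining of two stationary Gaussian processes. Olkin and Pukelsheim [3] solved the problem for vectors. In both cases a jointly Gaussian coupling is optimal, because the cost involves only covariances. This argument is unavailable for other costs. A coupling can leave two coordinates uncorrelated and still tie their squares together, and it can make one process an arbitrary nonlinear function of the other.

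The same difficulty underlies the *disjointness problem* for Gaussian systems, which asks for a criterion for disjointness in terms of the underlying orthogonal representations. For the group $\mathbb Z$, Lemańczyk and Parreau [4] treated spectral measures carried by independent sets. Lemańczyk, Parreau and Thouvenot [5] solved the problem when all ergodic self-joinings of one of the two systems are Gaussian. We know of no published criterion for general Gaussian actions of nonabelian groups, and of no quantitative counterpart without a group.

In this paper, we show that if no jointly Gaussian coupling can correlate the coordinates of Gaussian processes, then no coupling at all can make them dependent. The statement is quantitative, is free of the dimension, and needs no stationarity. Applied on Følner sets, it solves the disjointness problem for amenable groups. Section II formulates the problem, and Section III states the results and the tools. Section IV proves the converse, which bounds the dependence of all couplings. Section V constructs dependent couplings, and Section VI concludes. The appendices prove the technical lemmas and the corollaries.

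*Notations:* Hilbert spaces are real and separable unless they are explicitly complexified. We write $|x|$ for the norm of a vector and $x\otimes y$ for the operator $z\mapsto\langle y,z\rangle x$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. A contraction is an operator of norm at most one. The standard Gaussian measure is $\gamma$, relative entropy is $D(\cdot\|\cdot)$, and mutual information is $I(\cdot\,;\cdot)$. The symbol $C_r$ denotes a constant that depends only on $r$ and may change from line to line. Logarithms are natural.

## II. Problem Formulation

### A. Operational definitions

Fix $r\ge2$ and a probability space $(T,\mu)$. For $j=1,\dots,r$, let $H^j$ be a Hilbert space and let $a^j:T\to H^j$ be measurable, with $|a^j(t)|\le1$. Let $\xi^j$ be an isonormal process on $H^j$, that is, a centered Gaussian process with $\mathbb E[\xi^j(h)\xi^j(h')]=\langle h,h'\rangle$. The processes that we study are
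$$X^j(t)=\xi^j(a^j(t)),\qquad t\in T.$$
Every centered Gaussian vector with variances at most one has this form, with $T$ finite.

A *coupling* is any realization of $\xi^1,\dots,\xi^r$ on a common probability space. Write $X(t)=(X^1(t),\dots,X^r(t))$. For a law $P$ on $\mathbb R^r$ with marginals $P_1,\dots,P_r$, define
$$\operatorname{dep}(P)=\sup_f\Big|\int f\,dP-\int f\,d(P_1\otimes\dots\otimes P_r)\Big|,$$
where $f$ ranges over the $1$-Lipschitz functions on $\mathbb R^r$. This is the $1$-Wasserstein distance from independence. The fundamental limit is
$$\Delta=\sup_{\text{couplings}}\int\operatorname{dep}\big(\operatorname{Law}X(t)\big)\,d\mu(t).\tag{1}$$

### B. Gaussian couplings

For a contraction $U:H^l\to H^j$, take an independent isonormal process $\xi'$ on $H^j$ and set
$$\xi^j(h)=\xi^l(U^*h)+\xi'\big((I-UU^*)^{1/2}h\big).\tag{2}$$
This is a jointly Gaussian coupling with $\mathbb E[\xi^j(h)\xi^l(h')]=\langle h,Uh'\rangle$. Every jointly Gaussian coupling of $\xi^j$ and $\xi^l$ has such a law. The largest average correlation attainable in this way is
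$$\delta=\max_{j\ne l}\ \sup_{\|U\|\le1}\int|\langle a^j(t),Ua^l(t)\rangle|\,d\mu(t).\tag{3}$$
By the duality of the operator and trace norms,
$$\delta=\max_{j\ne l}\ \sup_{\|W\|_\infty\le1}\Big\|\int W(t)\,a^j(t)\otimes a^l(t)\,d\mu(t)\Big\|_1,\tag{4}$$
where $W$ is a real function on $T$. Thus $\delta$ is determined by the covariances through linear algebra alone.

### C. Gaussian actions

Let $\Gamma$ be a locally compact second countable group, and let $\pi^j$ be a strongly continuous orthogonal representation of $\Gamma$ on $H^j$. The transformations $\xi^j\mapsto\xi^j\circ\pi^j(g)^{-1}$ define the *Gaussian action* of $\pi^j$. A *joining* is a coupling whose law is preserved when these transformations are applied to all the processes with the same $g\in\Gamma$. The actions are *mutually disjoint* if $\xi^1,\dots,\xi^r$ are independent in every joining. For $r=2$ we say *disjoint*.

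The contractions from $H^l$ to $H^j$ form a compact metrizable space in the weak operator topology. The group acts continuously on this space by
$$g\cdot U=\pi^j(g)\,U\,\pi^l(g)^{-1}.$$

**Definition 1.** A *random intertwiner* between $\pi^l$ and $\pi^j$ is a Borel probability measure on the contractions that is invariant under this action. It is *nonzero* if it is not the point mass at $0$.

An ordinary intertwining contraction corresponds to a point mass.

### D. Related work

Mordant and Segers [6] measured the dependence between Gaussian vectors by a Wasserstein distance from independence. They maximized it over jointly Gaussian couplings and left the comparison with arbitrary couplings open. Schrott [7] recently showed that Gaussian couplings are extremal when the marginals are scalar. Those works concern the joint law of whole vectors. In (1), the coupling acts on whole processes but is tested at a single index, and the issue is uniformity in the dimension.

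The closest result on disjointness is that of [5]. Under its hypothesis on self-joinings, the only obstruction is an overlap between one spectral measure and a translate of the other. Lemańczyk, Parreau and Roy [8] proved that infinitely divisible systems, Gaussian ones included, are disjoint from several non-Gaussian classes. For nonabelian groups, Hayes [9] computed the sofic entropy of Gaussian actions. Entropy values alone do not decide disjointness between two actions of zero entropy.

Furstenberg also asked whether disjointness from two systems implies disjointness from their product. This remains open for weakly mixing transformations of zero entropy; see Kousek [10]. Theorem 2 gives a stronger property within the Gaussian class.

## III. Main Results

### A. Preliminary: decorrelation

The covariance operator $S^j=\int a^j(t)\otimes a^j(t)\,d\mu(t)$ has trace at most one and satisfies
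$$\int\langle a^j(t),x\rangle^2\,d\mu(t)=\langle S^jx,x\rangle.\tag{5}$$
The values of $\xi^j$ on an orthonormal eigenbasis of $S^j$ are independent standard Gaussians. We group the eigenvalues of all $r$ operators into common, well separated blocks. For an integer $B\ge2$, put
$$R=B^2,\qquad\Lambda=R^B.$$

**Lemma 1 (Separated blocks).** There are an integer $K$, levels $\theta_k=\theta_1\Lambda^{-(k-1)}$, and, for each $j$, mutually orthogonal finite-dimensional subspaces $H^j_1,\dots,H^j_K$ spanned by eigenvectors of $S^j$, such that:

1. every eigenvalue $\lambda$ of $S^j$ on $H^j_k$ satisfies $R\theta_{k+1}<\lambda\le\theta_k$;
2. the eigenvalues of $S^1,\dots,S^r$ that are left out have sum at most $(r+1)/B$.

*Proof.* Give a positive eigenvalue $\lambda$ the index $n\ge0$ for which $R^{-n-1}<\lambda\le R^{-n}$. All eigenvalues together have sum at most $r$. So for some $c\in\{0,\dots,B-1\}$, those with index congruent to $c$ modulo $B$ have sum at most $r/B$. Discard them. At a further cost of at most $1/B$, discard all but finitely many of the others. Put $n_k=c+1+(k-2)B$ and $\theta_k=R^{-n_k}$. Block $k$ consists of the retained eigenvalues with index in $[n_k,\,n_k+B-2]$. ∎

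Let $a^j_k(t)$ be the projection of $a^j(t)$ on $H^j_k$. Let $\xi^j_k\in H^j_k$ be the standard Gaussian vector that represents $\xi^j$ on that subspace. Define
$$N_k=\sum_j\dim H^j_k,\qquad m_k=\sum_j\int|a^j_k(t)|^2\,d\mu(t).$$
Since $m_k$ is the sum of the eigenvalues in block $k$, Lemma 1 gives
$$N_k\theta_k\le\Lambda m_k,\qquad N_k\theta_{k+1}\le m_k/R,\qquad\sum_km_k\le r.\tag{6}$$

The $\theta_k$ play the role of water levels in reverse waterfilling [11]. Describing the coordinates above a level costs information proportional to their number. By the second inequality in (6), that information is too small to disturb the coordinates below the level.

### B. Dependence and disjointness

**Theorem 1.** For every $r\ge2$ there is a nondecreasing function $\omega_r$, with $\omega_r(s)\to0$ as $s\to0$, such that for all $(T,\mu)$ and all $a^1,\dots,a^r$ as in Section II-A,
$$\frac{\delta}{e}\le\Delta\le\omega_r(\delta).\tag{7}$$

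The upper bound is proved in Section IV and the lower bound in Section V. Theorem 4 below gives an explicit rate for characteristic functions.

**Theorem 2.** Let $\Gamma$ be an amenable locally compact second countable group, with strongly continuous orthogonal representations $\pi^1,\dots,\pi^r$. The following are equivalent.

1. The Gaussian actions of $\pi^1,\dots,\pi^r$ are mutually disjoint.
2. For all $j\ne l$, in every joining of the $j$-th and $l$-th actions, $\xi^j(h)^2$ and $\xi^l(h')^2$ are uncorrelated for all $h$ and $h'$.
3. For all $j\ne l$, there is no nonzero random intertwiner between $\pi^l$ and $\pi^j$.

In particular, pairwise disjoint Gaussian actions of $\Gamma$ are mutually disjoint.

No ergodicity, mixing or multiplicity assumption is made. Amenability, however, cannot be dropped.

**Theorem 3.** Every countable group that contains a nonabelian free subgroup has two orthogonal representations that admit no nonzero random intertwiner and whose Gaussian actions are not disjoint.

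The next two corollaries make the criterion easier to check.

**Corollary 1.** Let $\Gamma$ be as in Theorem 2. If no nonzero bounded operator intertwines the symmetric tensor squares of $\pi^1$ and $\pi^2$, then the two Gaussian actions are disjoint.

Spectral disjointness of the actions would require the same condition between every pair of Wiener chaoses. Corollary 1 says that the second chaos alone suffices.

**Corollary 2.** Suppose in addition that $\Gamma$ is abelian. Let $\sigma^1,\sigma^2$ be the maximal spectral types of the complexified representations. The two Gaussian actions are disjoint if and only if $\sigma^1$ is singular to every translate of $\sigma^2$.

This is the form that the criterion takes in the setting of [5]. For example, isotropic monochromatic Gaussian waves on $\mathbb R^d$, $d\ge2$, with distinct wavelengths are mutually disjoint. Indeed, two spheres of different radii meet in a set of surface measure zero, however they are translated.

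*Remark 1.* For nonabelian groups, translates cannot simply be replaced by twists with finite-dimensional representations. Let the two generators of the discrete Heisenberg group act on $\ell^2(\mathbb Z;\mathbb C)$, viewed as a real space, by the shift and by multiplication with $e^{i\alpha n}$. For any two parameters $\alpha,\beta$, a diagonal operator with independent uniform phases is a nonzero random intertwiner. But the center acts with roots of unity as eigenvalues in every finite-dimensional unitary representation. So if $\alpha\pm\beta\notin2\pi\mathbb Q$, no such twist of one representation shares a subrepresentation with the other.

Theorem 1 also applies where there is no limiting group action to exploit. The *random spherical harmonic* of degree $\ell$ is the Gaussian process on the sphere $S^2$ with covariance $P_\ell(s\cdot t)$, where $P_\ell$ is the Legendre polynomial. We take $\mu$ to be normalized area.

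**Corollary 3.** For two random spherical harmonics of degrees $\ell$ and $\ell'$, there are absolute constants $c,C>0$ such that
$$c\,(1+|\ell-\ell'|)^{-3/2}\le\delta\le C\,(1+|\ell-\ell'|)^{-1/4}.\tag{8}$$
Consequently, for $r$ sequences of degrees, $\Delta\to0$ if and only if $\min_{j\ne l}|\ell_j-\ell_l|\to\infty$.

This includes degrees such as $\ell$ and $\ell+\lfloor\log\ell\rfloor$, for which the two fields have the same local scaling limit. The three corollaries are proved in Appendix D.

### C. Technical tools

*1) Making a coupling sequential.* For one process, different blocks are independent. Under a coupling, however, a block of one process may depend on earlier blocks of the others. The first tool removes this dependence at small cost.

**Lemma 2.** For every coupling there are, on an extension of the probability space, a filtration $(\mathcal F_k)_{k=0}^K$ and vectors $\tilde\xi^j_k\in H^j_k$ with the following properties. Each $\tilde\xi^j_k$ is standard Gaussian, $\mathcal F_k$-measurable and independent of $\mathcal F_{k-1}$. For each $j$,
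$$\int\mathbb E\Big(\sum_k\langle a^j_k(t),\tilde\xi^j_k-\xi^j_k\rangle\Big)^2d\mu(t)\le C_r\frac{\log R}{R}.\tag{9}$$

*Proof.* Appendix B. ∎

The *joint* conditional law of $\tilde\xi^1_k,\dots,\tilde\xi^r_k$ given $\mathcal F_{k-1}$ can still be an arbitrary coupling.

*2) The nonlinear part of a coupling on one block.* The second tool controls such a coupling once its covariance has been subtracted.

**Lemma 3.** Let $H^1,\dots,H^r$ have finite total dimension $N$. Suppose that $\|S^j\|\le\theta$ for all $j$, and that $N\theta\le\Lambda m$, where $m=\sum_j\operatorname{tr}S^j$. Define
$$\kappa=\max_{j\ne l}\ \sup_{\|U\|\le1}\int\langle a^j(t),Ua^l(t)\rangle^2\,d\mu(t).\tag{10}$$
For any coupling, put $\mathcal E^j(t)=\exp\big(iX^j(t)+|a^j(t)|^2/2\big)$ and
$$\rho(t)=\mathbb E\prod_j\mathcal E^j(t)-1+\sum_{j<l}\mathbb E\big[X^j(t)X^l(t)\big].\tag{11}$$
Then, for every $L\ge1$,
$$\int|\rho(t)|\,d\mu(t)\le C_r\sqrt\Lambda\,\Big(\frac mL+e^{rL^2/2}\,m^{3/4}\kappa^{1/4}\Big).\tag{12}$$

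*Proof.* Appendix C. ∎

The proof adds Gaussian noise of large amplitude $L$ to all processes but one, and amplifies the test function so that its mean is unchanged. Smoothing of this kind was used to bound Gaussian chaoses and random tensors by Latała [12] and, in an information-theoretic form, by Aden-Ali [13]. The exponents $3/4$ and $1/4$ in (12) add up to one, which allows us to sum over arbitrarily many blocks.

## IV. Converse

For a random vector $X$ in $\mathbb R^r$, define
$$\mathsf c(X)=\mathbb E\,e^{i\sum_jX^j}-\prod_j\mathbb E\,e^{iX^j}.$$

**Theorem 4 (Converse).** Let $B\ge2$ be an integer, and suppose that $\delta\le\exp(-4rB^{2B+2})$. Then every coupling satisfies
$$\int|\mathsf c(X(t))|\,d\mu(t)\le\frac{C_r}{\sqrt B}.\tag{13}$$

### A. Proof of Theorem 4

*Step 1: reduction to a sequential coupling.* Take the blocks of Lemma 1 and the vectors of Lemma 2. Put
$$\tilde X^j(t)=\sum_k\langle a^j_k(t),\tilde\xi^j_k\rangle.$$
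By part 2 of Lemma 1, by (9), and since $\log R/R\le1/B$,
$$\int\mathbb E\big(X^j(t)-\tilde X^j(t)\big)^2d\mu(t)\le C_r/B.$$
We have $|\mathsf c(X)-\mathsf c(\tilde X)|\le2\sum_j\mathbb E|X^j-\tilde X^j|$. It therefore suffices to prove (13) for $\tilde X$.

*Step 2: a compensated product.* This step adapts a standard device from martingale central limit theory; compare McLeish [14]. Fix $t$ and omit it from the notation. Define
$$Z_k=\prod_j\exp\big(i\langle a^j_k,\tilde\xi^j_k\rangle+|a^j_k|^2/2\big).$$
Each $\tilde X^j$ is Gaussian with variance $\sum_k|a^j_k|^2$. Hence
$$|\mathsf c(\tilde X)|\le\Big|\mathbb E\prod_kZ_k-1\Big|.\tag{14}$$

The operator $U^{jl}_k=\mathbb E[\tilde\xi^j_k\otimes\tilde\xi^l_k\mid\mathcal F_{k-1}]$ is a contraction, by the Cauchy–Schwarz inequality. Put
$$A_k=\sum_{j<l}\langle a^j_k,U^{jl}_ka^l_k\rangle.$$
Then
$$\mathbb E[Z_k\mid\mathcal F_{k-1}]=1-A_k+\rho_k,$$
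where $\rho_k$ is the quantity (11) for the conditional law of block $k$.

We have $\sum_k|A_k|\le r^2$ and $\prod_k|Z_k|\le e^{r/2}$, with $|Z_k|\ge1$. So the products
$$Q_k=\prod_{h\le k}Z_he^{A_h},\qquad Q_0=1,$$
are bounded by $C_r$. The variable $A_k$ is $\mathcal F_{k-1}$-measurable, and $|(1-x)e^x-1|\le C_rx^2$ for $|x|\le r^2$. Therefore
$$\big|\mathbb E[Q_k-Q_{k-1}\mid\mathcal F_{k-1}]\big|\le C_r\big(A_k^2+|\rho_k|\big).$$
Also $|Q_K-\prod_kZ_k|\le C_r|\sum_kA_k|$. With (14), these bounds give
$$|\mathsf c(\tilde X)|\le C_r\,\mathbb E\Big[\,\Big|\sum_kA_k\Big|+\sum_kA_k^2+\sum_k|\rho_k|\,\Big].\tag{15}$$

*Step 3: integration over $t$.* For each outcome and each pair $j<l$, the direct sum $\bigoplus_kU^{jl}_k$, extended by zero, is a contraction from $H^l$ to $H^j$. It does not depend on $t$. By (3),
$$\int\Big|\sum_kA_k\Big|\,d\mu\le r^2\delta.\tag{16}$$

Let $\kappa_k$ be the quantity (10) for block $k$. Take any contractions $U_k:H^l_k\to H^j_k$ and independent uniform signs $\varepsilon_k$. Since $|\langle a^j,Ua^l\rangle|\le1$ for every contraction $U$,
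$$\sum_k\int\langle a^j_k,U_ka^l_k\rangle^2d\mu=\mathbb E_\varepsilon\int\Big\langle a^j,\Big(\bigoplus_k\varepsilon_kU_k\Big)a^l\Big\rangle^2d\mu\le\delta.$$
It follows that
$$\sum_k\kappa_k\le r^2\delta,\qquad\sum_k\int A_k^2\,d\mu\le C_r\delta.\tag{17}$$

Almost surely, the conditional law of block $k$ given $\mathcal F_{k-1}$ is a coupling of standard Gaussian vectors. By (6), Lemma 3 applies to it with $\theta=\theta_k$. Hölder's inequality, (6) and (17) then yield
$$\sum_k\int|\rho_k|\,d\mu\le C_r\sqrt\Lambda\,\Big(\frac1L+e^{rL^2/2}\delta^{1/4}\Big).\tag{18}$$

Choose $L=B^{B+1}$, so that $\sqrt\Lambda=L/B$. The hypothesis reads $\delta\le e^{-4rL^2}$. The right side of (18) is thus at most $C_r(1+Le^{-rL^2/2})/B\le C_r/B$. Substituting (16)–(18) into the integral of (15) completes the proof. ∎

### B. The upper bound in Theorem 1

Let $\mathcal P$ be the set of laws on $\mathbb R^r$ whose marginals are centered Gaussian with variances at most one. It is compact in the $1$-Wasserstein metric. Both $\operatorname{dep}$ and
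$$\Xi(P)=\int_{[0,1]^r}\Big|\widehat P(\alpha)-\prod_j\widehat P_j(\alpha_j)\Big|\,d\alpha$$
are continuous on $\mathcal P$. Here the hat denotes the characteristic function.

The characteristic function of any $P\in\mathcal P$ is entire, by Hölder's inequality. So $\Xi(P)=0$ implies that $P$ is a product measure. By compactness, for every $\epsilon>0$ there is a constant $C_{r,\epsilon}$ such that
$$\operatorname{dep}(P)\le\epsilon+C_{r,\epsilon}\,\Xi(P),\qquad P\in\mathcal P.$$

Replacing $a^j$ by $\alpha_ja^j$, with $\alpha_j\in[0,1]$, does not increase $\delta$. Theorem 4 and Fubini's theorem therefore show that
$$\Delta\le\epsilon+C_{r,\epsilon}C_r/\sqrt B\quad\text{whenever}\quad\delta\le\exp(-4rB^{2B+2}).$$
Since $\Delta\le C_r$ always holds, this proves the existence of $\omega_r$. ∎

### C. Proof that 3 implies 1 in Theorem 2

Amenability provides compact sets $F_n\subset\Gamma$ of positive left Haar measure such that $|gF_n\triangle F_n|/|F_n|\to0$ for every $g$ [15]. Fix vectors $h^j\in H^j$ of norm at most one. Take $T=F_n$ with normalized Haar measure $\mu_n$, and take $a^j(t)=\pi^j(t^{-1})h^j$. The quantity (3) becomes
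$$\delta_n=\max_{j\ne l}\ \sup_{\|U\|\le1}\int_{F_n}|\langle h^j,(t\cdot U)h^l\rangle|\,d\mu_n(t).$$

We claim that $\delta_n\to0$. Otherwise there are a pair $j\ne l$, a subsequence, and contractions $U_n$ for which the integrals stay bounded away from zero. Let $\nu_n$ be the law of $t\cdot U_n$ when $t$ has law $\mu_n$, and let $\nu$ be a weak limit point. The Følner property makes $\nu$ invariant. The function $U\mapsto|\langle h^j,Uh^l\rangle|$ is continuous, so its integral against $\nu$ is positive. Thus $\nu$ is a nonzero random intertwiner, contrary to condition 3.

Now consider any joining. The law of $X(t)$ does not depend on $t$, and it equals the law $P$ of $(\xi^1(h^1),\dots,\xi^r(h^r))$. Theorem 1 gives $\operatorname{dep}(P)\le\omega_r(\delta_n)\to0$, so $P$ is a product measure. By scaling,
$$\mathbb E\exp\Big(i\sum_j\xi^j(h^j)\Big)=\prod_j\mathbb E\exp\big(i\xi^j(h^j)\big)$$
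for all vectors $h^j$. Each $\xi^j$ is linear, so the processes are independent. ∎

## V. Achievability

### A. The lower bound in Theorem 1

Couple $\xi^j$ and $\xi^l$ by (2), and let the other processes be independent. The function $f(x)=\sin x_j\sin x_l$ is $1$-Lipschitz and has mean zero under the product of the marginals. Under the coupling,
$$\mathbb Ef(X(t))=e^{-(|a^j(t)|^2+|a^l(t)|^2)/2}\sinh\langle a^j(t),Ua^l(t)\rangle.$$
The absolute value of this expression is at least $|\langle a^j(t),Ua^l(t)\rangle|/e$. Integrating and optimizing over $U$, $j$ and $l$ gives $\Delta\ge\delta/e$. ∎

### B. Completion of the proof of Theorem 2

Condition 1 implies condition 2, because a joining of two of the actions extends to all of them by adjoining the others independently.

Suppose that condition 3 fails, and let $\nu$ be a nonzero random intertwiner. Draw $U$ from $\nu$, and then couple $\xi^j$ and $\xi^l$ by (2). Conditionally on $U$, both processes are isonormal, so the mixture is a coupling. Acting by $g$ replaces $U$ by $g\cdot U$, so the mixture is a joining. Finally,
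$$\operatorname{Cov}\big(\xi^j(h)^2,\xi^l(h')^2\big)=2\int\langle h,Uh'\rangle^2\,d\nu(U).$$
By separability, this is positive for some $h,h'$. Hence condition 2 fails. ∎

### C. Proof of Theorem 3

The construction is a version of the factor map of Ornstein and Weiss [16]. Let $x,y\in\Gamma$ freely generate a free group, and put $\mathcal V=\Gamma/\langle x\rangle\sqcup\Gamma/\langle y\rangle$. Let $\pi^1$ and $\pi^2$ be the permutation representations on $\ell^2(\mathcal V)$ and $\ell^2(\Gamma)$, with standard bases $(e_v)$ and $(e_g)$.

Let $\nu$ be a random intertwiner. Every $v\in\mathcal V$ is fixed by an element $s$ of infinite order. By invariance, $\int\langle e_v,Ue_{s^ng}\rangle^2d\nu$ does not depend on $n$. The sum of these integrals over $n$ is at most $\int|U^*e_v|^2d\nu\le1$. They must all vanish, so $\nu$ is the point mass at $0$.

Next, regard $g\in\Gamma$ as an edge that joins $g\langle x\rangle$ to $g\langle y\rangle$. The resulting graph on $\mathcal V$ is a forest, since a cycle would give a nontrivial relation between $x$ and $y$. Let $\varepsilon_v$ be the sign of $\xi^1(e_v)$. Every nonempty finite set of edges has a vertex that lies on exactly one of them. Consequently, the products $\varepsilon_{g\langle x\rangle}\varepsilon_{g\langle y\rangle}$ are independent uniform signs.

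Take independent standard Gaussians $(G_g)_{g\in\Gamma}$, independent of $\xi^1$, and define
$$\xi^2(e_g)=\varepsilon_{g\langle x\rangle}\,\varepsilon_{g\langle y\rangle}\,|G_g|.$$
Then $\xi^2$ is isonormal and the coupling is invariant. It is not independent, because
$$\mathbb E\big[\xi^2(e_g)\,\xi^1(e_{g\langle x\rangle})\,\xi^1(e_{g\langle y\rangle})\big]=(\mathbb E|G_g|)^3>0.\qquad∎$$

## VI. Conclusion

We showed that, uniformly in the dimension, the coordinates of Gaussian processes can be made dependent only if a jointly Gaussian coupling can make them correlated (Theorem 1). This settles the disjointness problem for Gaussian actions of amenable groups (Theorem 2). Two tools may be useful elsewhere.

- Lemma 2 replaces an arbitrary coupling by one that is sequential across spectral scales. It uses only a count of dimensions above each water level.
- Lemma 3 bounds the nonlinear part of a coupling by a quantity that can be summed over scales.

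Several questions remain.

- The optimal modulus $\omega_r$ is unknown. The rate in Theorem 4 is only doubly logarithmic in $1/\delta$, and we do not know whether a power of $\delta$ is possible.
- Theorems 2 and 3 leave out nonamenable groups without free subgroups. We do not know whether the criterion characterizes amenability among countable groups.
- The exact order of $\delta$ in (8), and the order of $\Delta$ for spherical harmonics, are not determined here.

## Appendix A: Classical inequalities

We use the following facts.

**(F1) Gaussian channel bound** [17, Ch. 9]. Let $V\in\mathbb R^N$ have coordinates of unit variance, with arbitrary dependence. If $Z$ is an independent standard Gaussian vector and $s>0$, then
$$I(V;V+sZ)\le\frac N2\log(1+s^{-2}).$$

**(F2) Talagrand's inequality** [18]. Every law $P$ on $\mathbb R^N$ can be coupled with $\gamma$ at mean squared distance at most $2D(P\|\gamma)$. In particular, the mean of $P$ has squared norm at most $2D(P\|\gamma)$.

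When $P$ has a positive density, an explicit such coupling is given by the triangular map $\tau_P$. Its $n$-th coordinate is the standard Gaussian quantile of the conditional distribution function of $x_n$ given $x_1,\dots,x_{n-1}$, evaluated at $x_n$. It sends $P$ to $\gamma$. The one-dimensional inequality and the chain rule for relative entropy give
$$\int|\tau_P(x)-x|^2\,dP(x)\le2D(P\|\gamma).$$
The formula for $\tau_P$ is jointly measurable in $x$ and in any parameter on which the density depends measurably.

**(F3) Gaussian Poincaré inequality.** For a smooth map $F$ between finite-dimensional Hilbert spaces and a standard Gaussian vector $Z$,
$$\mathbb E|F(Z)-\mathbb EF(Z)|^2\le\mathbb E\|\nabla F(Z)\|_F^2.$$

## Appendix B: Proof of Lemma 2

Let $z^j_k\in H^j_k$ be standard Gaussian vectors, independent of each other and of the coupling. Put
$$\hat\xi^j_k=\sqrt{1-1/R}\;\xi^j_k+R^{-1/2}z^j_k,\qquad\mathcal F_k=\sigma\big(\hat\xi^j_h:\ 1\le j\le r,\ h\le k\big).$$
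Each $\hat\xi^j_k$ is standard Gaussian. Its conditional law $P$ given $\mathcal F_{k-1}$ has a positive density, because it is a convolution with the law of $R^{-1/2}z^j_k$. Define
$$\tilde\xi^j_k=\tau_P(\hat\xi^j_k).$$
This vector is $\mathcal F_k$-measurable. Its conditional law given $\mathcal F_{k-1}$ is $\gamma$, so it is independent of $\mathcal F_{k-1}$.

Let $V$ collect the vectors $\xi^l_h$ for all $l$ and all $h<k$. Let $\hat V$ collect their noisy versions. Then $\hat\xi^j_k\to V\to\hat V$ is a Markov chain. By (F2), the data processing inequality and (F1),
$$\mathbb E|\tilde\xi^j_k-\hat\xi^j_k|^2\le2I(\hat\xi^j_k;\hat V)\le2I(V;\hat V)\le\log R\sum_{h<k}N_h.$$

The operator $S^j$ is block diagonal and has norm at most $\theta_k$ on $H^j_k$. Also $\sum_{k>h}\theta_k\le2\theta_{h+1}$. Hence (5) and (6) give
$$\int\mathbb E\Big(\sum_k\langle a^j_k,\tilde\xi^j_k-\hat\xi^j_k\rangle\Big)^2d\mu\le\log R\sum_k\theta_k\sum_{h<k}N_h\le2\log R\sum_hN_h\theta_{h+1}\le\frac{2r\log R}{R}.$$

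Finally, for each $t$,
$$\mathbb E\Big(\sum_k\langle a^j_k,\hat\xi^j_k-\xi^j_k\rangle\Big)^2\le\big(1-\sqrt{1-1/R}\big)^2+\frac1R\le\frac2R.$$
The last two bounds imply (9). ∎

## Appendix C: Proof of Lemma 3

We identify each $\xi^j$ with a standard Gaussian vector in $H^j$, and often omit $t$. Put $v(t)=\sum_j|a^j(t)|^2$, so that $\int v\,d\mu=m$.

*Step 1: the terms to be bounded.* Expand $\prod_j\big(1+(\mathcal E^j-1)\big)$. Terms with a single factor $\mathcal E^j-1$ have mean zero. For terms with two such factors, use
$$(\mathcal E^j-1)(\mathcal E^l-1)+X^jX^l=(\mathcal E^j-1)(\mathcal E^l-1-iX^l)+iX^l(\mathcal E^j-1-iX^j).$$
Thus $\rho(t)$ is a sum of at most $C_r$ terms of the form $\mathbb E[f_t(X^j)\Psi_t]$. Here $f_t(X^j)$ is either $\mathcal E^j-1$ or $iX^j$, and $\Psi_t$ has one of the forms
$$\mathcal E^l-1-iX^l\quad(l\ne j),\qquad\qquad\prod_{l\in J}(\mathcal E^l-1)\quad(j\notin J,\ |J|\ge2).\tag{19}$$

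Consider one term, and relabel so that $j=1$. After multiplying $f_t$ by a measurable factor of modulus one that depends only on $t$, it suffices to bound the modulus of
$$\mathcal J=\int\mathbb E[f_t(X^1)\Psi_t]\,d\mu(t).$$
We will use only that $\mathbb Ef_t(X^1)=0$ and $|f_t'|\le2$. Write $\xi=\xi^1$, $a=a^1$ and $\zeta=(\xi^2,\dots,\xi^r)$.

*Step 2: large noise.* Let $w\in H^1$ and $z=(z^2,\dots,z^r)$ be standard Gaussian vectors, independent of each other and of $(\xi,\zeta)$. Put $\zeta_L=\zeta+Lz$, and define
$$X_L^l=\langle a^l,\xi^l+Lz^l\rangle,\qquad\mathcal E_L^l=\exp\big(iX_L^l+(1+L^2)|a^l|^2/2\big).$$
Let $\Psi_{L,t}$ be obtained from (19) by replacing $X^l,\mathcal E^l$ with $X_L^l,\mathcal E_L^l$. Write $\mathbb E_z$ for expectation over $z$ alone. The $z^l$ are independent, $\mathbb E_z\mathcal E_L^l=\mathcal E^l$ and $\mathbb E_zX_L^l=X^l$. Hence
$$\mathbb E_z\Psi_{L,t}=\Psi_t,\qquad\mathbb E|\Psi_t|^2\le C_r\,v(t).\tag{20}$$
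For the second bound, we used $|\mathcal E^l|\le e^{1/2}$, together with
$$\mathbb E|\mathcal E^l-1|^2=e^{|a^l|^2}-1,\qquad\mathbb E|\mathcal E^l-1-iX^l|^2=e^{|a^l|^2}-1-|a^l|^2.$$

The gradient of $\Psi_{L,t}$ with respect to $z^l$ is $L\,u^l(t)\,a^l(t)$ for a complex scalar $u^l(t)$. When it is not identically zero, this scalar is
$$i(\mathcal E_L^l-1)\qquad\text{or}\qquad i\,\mathcal E_L^l\prod_{l'\in J\setminus\{l\}}(\mathcal E_L^{l'}-1),$$
according to the two cases of (19). In both cases it contains at least one factor $\mathcal E_L^{l'}-1$. We have $|\mathcal E_L^{l'}|\le e^{(1+L^2)/2}$ and
$$\mathbb E|\mathcal E_L^{l'}-1|^2=e^{(1+L^2)|a^{l'}|^2}-1\le e^{1+L^2}|a^{l'}|^2.$$
Therefore
$$|u^l(t)|\le C_re^{rL^2/2},\qquad\mathbb E|u^l(t)|^2\le C_re^{rL^2}v(t).\tag{21}$$

*Step 3: the information bound.* We use the rotation argument of Maurey and Pisier [19]. Define the random function
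$$\Phi(x)=\int f_t(\langle a(t),x\rangle)\,\Psi_{L,t}\,d\mu(t),\qquad x\in H^1.$$
By (20), $\mathbb E\Phi(\xi)=\mathcal J$. Since $w$ is independent of $\zeta_L$, we have $\mathbb E\Phi(w)=0$. Put
$$\xi_\varphi=\xi\sin\varphi+w\cos\varphi,\qquad\dot\xi_\varphi=\xi\cos\varphi-w\sin\varphi.$$
These are independent standard Gaussian vectors. Differentiating $\Phi(\xi_\varphi)$ in $\varphi$ gives
$$\mathcal J=\int_0^{\pi/2}\mathbb E\langle V_\varphi,\dot\xi_\varphi\rangle\,d\varphi,\qquad V_\varphi=\int f_t'(\langle a,\xi_\varphi\rangle)\,\Psi_{L,t}\,a\,d\mu,$$
where the inner product is extended complex linearly in its first argument.

The vector $V_\varphi$ is a function of $(\xi_\varphi,\zeta_L)$. By (F2), the independence of $\xi_\varphi$ and $\dot\xi_\varphi$, the data processing inequality and (F1),
$$\mathbb E\big|\mathbb E[\dot\xi_\varphi\mid\xi_\varphi,\zeta_L]\big|^2\le2I(\dot\xi_\varphi;\xi_\varphi,\zeta_L)\le2I(\xi,w;\zeta_L)\le2I(\zeta;\zeta_L)\le\frac N{L^2}.$$
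The Cauchy–Schwarz inequality now gives
$$|\mathcal J|^2\le\frac{\pi^2}4\cdot\frac N{L^2}\,\sup_\varphi\mathbb E|V_\varphi|^2.\tag{22}$$

*Step 4: the size of $V_\varphi$.* For a bounded real function $W$ on $T$, put $M^l(W)=\int W\,a\otimes a^l\,d\mu$. Write $\|W\|_2$ for its norm in $L^2(\mu)$. By (5), (10) and the Cauchy–Schwarz inequality,
$$\Big|\int Wa\,d\mu\Big|^2\le\theta\|W\|_2^2,\qquad\|M^l(W)\|\le\theta\|W\|_\infty,\qquad\|M^l(W)\|_1\le\sqrt\kappa\,\|W\|_2.\tag{23}$$
Since $\|M\|_F^2\le\|M\|\,\|M\|_1$, it follows that
$$\|M^l(W)\|_F^2\le2\theta\sqrt\kappa\,\|W\|_\infty\|W\|_2.\tag{24}$$
By separating real and imaginary parts, both (24) and the first bound in (23) hold for complex $W$ as well.

The vector $\xi_\varphi$ does not involve $z$. So (20) and (23) give
$$\mathbb E|\mathbb E_zV_\varphi|^2\le4\theta\int\mathbb E|\Psi_t|^2\,d\mu\le C_r\theta m.$$
The derivative of $V_\varphi$ with respect to $z^l$ is $L\,M^l(W^l)$, where $W^l(t)=f_t'(\langle a,\xi_\varphi\rangle)\,u^l(t)$. Apply (F3) in $z$, conditionally on $(\xi,\zeta,w)$. Then (21) and (24) give
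$$\mathbb E|V_\varphi-\mathbb E_zV_\varphi|^2\le L^2\sum_l\mathbb E\|M^l(W^l)\|_F^2\le C_rL^2e^{rL^2}\theta\sqrt{\kappa m}.$$

Add these two estimates, substitute into (22), and use $N\theta\le\Lambda m$. The result is
$$|\mathcal J|^2\le C_r\Lambda\Big(\frac{m^2}{L^2}+e^{rL^2}m^{3/2}\kappa^{1/2}\Big),$$
which proves (12). ∎

## Appendix D: Proofs of the corollaries

### A. Proof of Corollary 1

Let $\nu$ be a random intertwiner. The weak integral $Q=\int U\otimes U\,d\nu(U)$ is a contraction from $H^2\otimes H^2$ to $H^1\otimes H^1$; in this proof, $\otimes$ denotes the Hilbert space tensor product. It preserves symmetric tensors. By the invariance of $\nu$, it intertwines the tensor squares of the representations. The hypothesis therefore gives
$$\int\langle h,Uh'\rangle^2\,d\nu=\langle h\otimes h,\,Q(h'\otimes h')\rangle=0$$
for all $h,h'$. So $\nu$ is the point mass at $0$, and Theorem 2 applies. ∎

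### B. Proof of Corollary 2

Suppose that $\sigma^1$ is not singular to some translate of $\sigma^2$. The spectral theorem provides a character $\chi$ and a nonzero contraction $V$ between the complexified spaces with $g\cdot V=\chi(g)V$ for all $g$. If $u$ is uniform on the unit circle, the law of $\operatorname{Re}(uV)$ is a nonzero random intertwiner. By Theorem 2, the actions are not disjoint.

Conversely, suppose that they are not disjoint. Theorem 2 gives a nonzero random intertwiner $\nu$. Choose $h,h'$ such that $f(U)=\langle h,Uh'\rangle$ is nonzero in $L^2(\nu)$. Write $\Gamma$ additively. Put $f_s(U)=f((-s)\cdot U)$, and let $\sigma_f$ be the spectral measure of $f$ for this representation on $L^2(\nu)$. Define
$$\Theta(s,t)=\int f_s(U)\,\langle\pi^1(t)h,Uh'\rangle\,d\nu(U).$$

This is a matrix coefficient of a representation of $\Gamma\times\Gamma$ on $L^2(\nu;H^1)$, taken between the product vector $U\mapsto f(U)h$ and the vector $U\mapsto Uh'$. Hence $\Theta$ is the Fourier transform of a complex measure $\eta\ll\sigma_f\otimes\sigma^1$. This measure is nonzero, because $\Theta(0,0)=\int f^2d\nu>0$.

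Substituting $t\cdot U$ for $U$ and using the invariance of $\nu$ gives
$$\Theta(s,t)=\int f_{s-t}(U)\,\langle U^*h,\pi^2(-t)h'\rangle\,d\nu(U).$$
By the same argument, $\eta$ is the image of a measure $\eta'\ll\sigma_f\otimes\sigma^2$ under the map $(\chi,\psi)\mapsto(\chi,\overline{\chi\psi})$.

The type $\sigma^2$ is invariant under complex conjugation, since $\pi^2$ is real. Thus $\eta$ is absolutely continuous with respect to two measures that have the same first marginal $\sigma_f$. Their conditional measures at $\chi$ are $\sigma^1$ and a translate of $\sigma^2$, respectively. If these were mutually singular for every $\chi$, then the two measures would be mutually singular, by the measurable Lebesgue decomposition of kernels. This would force $\eta=0$, a contradiction. ∎

### C. Proof of Corollary 3

Assume that $\ell\le\ell'$, and put $d=\ell'-\ell$. We may take $H^1,H^2$ to be the spaces of spherical harmonics of degrees $\ell,\ell'$. Then $S^1=I/(2\ell+1)$ and $S^2=I/(2\ell'+1)$.

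For a bounded real function $W$ on the sphere, let $M(W)=\int W\,a^1\otimes a^2\,d\mu$. Let $W_n$ be the component of $W$ of degree $n$. The Funk–Hecke formula gives
$$\|M(W)\|_F^2=\iint W(s)W(t)P_\ell(s\cdot t)P_{\ell'}(s\cdot t)\,d\mu(s)\,d\mu(t)=\sum_n\lambda_n\|W_n\|_2^2,$$
where $\lambda_n=\frac12\int_{-1}^1P_\ell P_{\ell'}P_n$.

By Adams' formula [20], $\lambda_n$ vanishes unless $n=d+2p$ with $0\le p\le\ell$. In that case,
$$\lambda_{d+2p}=\frac{b(p+d)\,b(p)\,b(\ell-p)}{(2\ell'+2p+1)\,b(\ell'+p)},\qquad b(k)=4^{-k}\binom{2k}k.$$
We write $\asymp$ for equality up to absolute constant factors. Since $b(k)\asymp(k+1)^{-1/2}$ and $(p+1)(\ell-p+1)\ge\ell+1$,
$$\max_n\lambda_n\asymp\lambda_d\asymp\big[(d+1)(\ell+1)(\ell'+1)\big]^{-1/2}.$$

The rank of $M(W)$ is at most $2\ell+1$. So for $\|W\|_\infty\le1$,
$$\|M(W)\|_1^2\le(2\ell+1)\max_n\lambda_n\le C(d+1)^{-1/2}.$$
By (4), this is the upper bound in (8).

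For the lower bound, take $W(t)=P_d(t\cdot t_0)$ for a fixed point $t_0$. Then $\|W\|_\infty=1$ and $\|M(W)\|_F^2=\lambda_d/(2d+1)$. By (5), $\|M(W)\|\le[(2\ell+1)(2\ell'+1)]^{-1/2}$. Hence
$$\|M(W)\|_1\ge\frac{\|M(W)\|_F^2}{\|M(W)\|}\ge c\,(d+1)^{-3/2}.$$
The last assertion of the corollary follows from (8) and Theorem 1. ∎

## References

[1] H. Furstenberg, "Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation," *Math. Systems Theory*, vol. 1, pp. 1–49, 1967.

[2] R. M. Gray, D. L. Neuhoff, and P. C. Shields, "A generalization of Ornstein's $\bar d$ distance with applications to information theory," *Ann. Probab.*, vol. 3, pp. 315–328, 1975.

[3] I. Olkin and F. Pukelsheim, "The distance between two random vectors with given dispersion matrices," *Linear Algebra Appl.*, vol. 48, pp. 257–263, 1982.

[4] M. Lemańczyk and F. Parreau, "On the disjointness problem for Gaussian automorphisms," *Proc. Amer. Math. Soc.*, vol. 127, pp. 2073–2081, 1999.

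[5] M. Lemańczyk, F. Parreau, and J.-P. Thouvenot, "Gaussian automorphisms whose ergodic self-joinings are Gaussian," *Fund. Math.*, vol. 164, pp. 253–293, 2000.

[6] G. Mordant and J. Segers, "Measuring dependence between random vectors via optimal transport," *J. Multivariate Anal.*, vol. 189, 2022.

[7] S. Schrott, "Couplings farthest from the independent Gaussian," arXiv:2609.10467.

[8] M. Lemańczyk, F. Parreau, and E. Roy, "Joining primeness and disjointness from infinitely divisible systems," *Proc. Amer. Math. Soc.*, vol. 139, pp. 185–199, 2011.

[9] B. Hayes, "Sofic entropy of Gaussian actions," arXiv:1509.07835.

[10] I. Kousek, "Disjointness in ergodic theory and lack of common factors," arXiv:2612.48550.

[11] A. N. Kolmogorov, "On the Shannon theory of information transmission in the case of continuous signals," *IRE Trans. Inf. Theory*, vol. 2, no. 4, pp. 102–108, 1956.

[12] R. Latała, "Estimates of moments and tails of Gaussian chaoses," *Ann. Probab.*, vol. 34, pp. 2315–2331, 2006.

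[13] I. Aden-Ali, "On the injective norm of sums of random tensors and the moments of Gaussian chaoses," arXiv:2503.10580.

[14] D. L. McLeish, "Dependent central limit theorems and invariance principles," *Ann. Probab.*, vol. 2, pp. 620–628, 1974.

[15] W. R. Emerson and F. P. Greenleaf, "Covering properties and Følner conditions for locally compact groups," *Math. Z.*, vol. 102, pp. 370–384, 1967.

[16] D. S. Ornstein and B. Weiss, "Entropy and isomorphism theorems for actions of amenable groups," *J. Analyse Math.*, vol. 48, pp. 1–141, 1987.

[17] T. M. Cover and J. A. Thomas, *Elements of Information Theory*, 2nd ed. Wiley, 2006.

[18] M. Talagrand, "Transportation cost for Gaussian and other product measures," *Geom. Funct. Anal.*, vol. 6, pp. 587–600, 1996.

[19] G. Pisier, "Probabilistic methods in the geometry of Banach spaces," in *Probability and Analysis*, Lecture Notes in Math., vol. 1206. Springer, 1986, pp. 167–241.

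[20] J. C. Adams, "On the expression of the product of any two Legendre's coefficients by means of a series of Legendre's coefficients," *Proc. Roy. Soc. London*, vol. 27, pp. 63–71, 1878.
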